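# Learning Ising models in total variation: the sample complexity of polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many samples a polynomial-time algorithm needs to fit an Ising model on $n$ spins in total variation. For bounded width, at any temperature, $O(n^2(\varepsilon^{-2}+\log^2 n))$ samples suffice. This attains the minimax rate and improves the previous bound $\tilde O(n^4/\varepsilon^2)$. Unless NP = RP, sparsity does not lower the exponent: models of degree 4 with bounded couplings require $n^{2-o(1)}$ samples in polynomial time, although $O(n\log n)$ suffice with unlimited computation. If nonzero couplings are at least $n^{-\gamma}$, the exact exponent is $\min\{2,\max\{1,2\gamma\}\}$. If couplings of size $\omega(\log n)$ are allowed, no polynomial-time algorithm exists unless NP = RP. This answers a question of Daskalakis, Kandiros and Yao.

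## 1. Introduction

An Ising model on $\{\pm1\}^n$, $n\ge2$, is a distribution
$$\mu(x)\propto \exp\Big(\sum_{i<j}J_{ij}x_ix_j+\sum_i h_ix_i\Big).$$
Its graph is the support of $J$. Its *width* is $\max_i(|h_i|+\sum_j|J_{ij}|)$.

An algorithm *learns* a class to accuracy $\varepsilon$ from $N$ samples if, given $N$ independent samples from any $\mu$ in the class, it outputs with probability at least $2/3$ the parameters of an Ising model $\hat\mu$ with $\mathrm{TV}(\mu,\hat\mu)\le\varepsilon$. The output need not belong to the class. It may be dense and have arbitrary couplings and fields.

The likelihood is intractable, so practical estimators use conditional distributions. Xue, Zou and Cai [XZC] showed that a computable penalized composite likelihood estimator matches an oracle that knows the graph. Among their conditions is that the weakest coupling is much larger than $\sqrt{\log n/N}$. We ask what computability costs in accuracy, and whether such a signal-strength condition is needed merely to fit the distribution.

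### Previous results

**Unlimited computation.** Devroye, Mehrabian and Reddad [DMR] proved that the minimax rate on a known graph with edge set $E$ is $\min\{1,\sqrt{(|E|+n)/N}\}$, up to constants. An unknown graph costs at most a factor $\sqrt{\log n}$. Thus $O(n^2/\varepsilon^2)$ samples suffice for all Ising models, and $O(n\log n/\varepsilon^2)$ for bounded degree, with no bound on the couplings.

**Polynomial time.** Graphs and parameters of bounded-width models can be recovered efficiently [Br, VMLC, KM]. In total variation, near-optimal sample bounds are known for trees [DP, BGPV] and for certain rapidly mixing models [DKY]. For general bounded-width models, the best bound we know is $\tilde O(n^4/\varepsilon^2)$, given by Daskalakis, Kandiros and Yao [DKY], building on [DDDK]. They obtain $\tilde O(n^3/\varepsilon^2)$ under an extra regularity assumption. They also ask whether Ising models can be learned in polynomial time in general.

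**Hardness.** Existing results concern other tasks: estimation from sufficient statistics [BGS, Mo], identity testing [B+], models with hidden spins [BMV], and generating new samples [RV]. Blanc, Koch, Strassle and Tan [BKST] derived computational–statistical tradeoffs from NP-hardness for specially constructed concept classes.

### New results

**Theorem 1 (the optimal rate at every temperature).** There is an absolute constant $C$ such that the following holds with $K=e^{C(1+\lambda)}$. Suppose $\mu$ has width at most $\lambda$, and its graph is contained in a known graph $G$ whose degrees are less than $d\le n$. Given $N\ge Knd\log^2n$ samples, a polynomial-time algorithm outputs an Ising model $\hat\mu$ such that, with probability at least $9/10$,
$$\mathrm{KL}(\mu\,\|\,\hat\mu)\le K\,nd/N .$$

Taking $G$ complete requires no knowledge of the graph. By Pinsker's inequality, $e^{O(1+\lambda)}n^2(\varepsilon^{-2}+\log^2n)$ samples then suffice for accuracy $\varepsilon$. For fixed $\lambda$ this matches the minimax rate of [DMR], whose lower bound uses only weak couplings.

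Let $\mathcal S(\alpha,\beta)$ be the class of zero-field models of maximum degree at most 4 whose nonzero couplings satisfy $\alpha\le|J_{ij}|\le\beta$. Below, $\varepsilon_0>0$ is a small absolute constant.

**Theorem 2 (a computational–statistical gap).** Fix $0<\gamma<1$. Unless NP = RP, no polynomial-time algorithm learns $\mathcal S(n^{-\gamma},3)$ to accuracy $\varepsilon_0$ from $o(n^{2\gamma})$ samples.

**Theorem 3 (general models cannot be learned efficiently).** Let $\beta=\beta(n)$. Unless NP = RP, no polynomial-time algorithm learns $\mathcal S(1,\beta)$ to accuracy $\varepsilon_0$ from $1\le N=o(e^{2\beta}/n)$ samples, even if it is given the graph. In particular, if $\beta/\log n\to\infty$, no algorithm running in time $\mathrm{poly}(n)$ learns this class.

Theorem 1 gives a $\mathrm{poly}(n)$-time learner for width $O(\log n)$, so this threshold is sharp.

**Corollary 4 (exact exponents).** Assume NP ≠ RP and fix $\gamma>0$. At accuracy $\varepsilon_0$, the sample complexity of $\mathcal S(n^{-\gamma},3)$ is $n^{1+o(1)}$. The infimum of the exponents $c$ for which a polynomial-time algorithm learns it from $O(n^c)$ samples is
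$$\min\{2,\max\{1,2\gamma\}\}.$$
For $\mathcal S(0,3)$, the statistical exponent is 1 and the polynomial-time exponent is 2.

*Proof.* The statistical upper bound is from [DMR]. For the lower bound, a perfect matching with couplings in $[1,2]$ encodes $\lfloor n/2\rfloor$ independent coins of unknown bias. Learning these takes $\Omega(n)$ samples by the usual Fano argument.

By [VMLC], the graph of a model in $\mathcal S(\alpha,3)$ can be recovered with probability $0.99$, in polynomial time, from $O(\alpha^{-2}\log n)$ samples. Theorem 1 on that graph, with fresh samples, gives the bound $\tilde O(n+n^{2\gamma})$. Theorem 1 on the complete graph gives $\tilde O(n^2)$. Theorem 2 supplies the remaining lower bounds, since the classes increase with $\gamma$. ∎

The signal-strength condition of [XZC] is therefore not needed statistically for fitting the distribution. When $N\le n^{2-\Omega(1)}$, it is needed computationally, up to its logarithm.

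Our lower bounds concern algorithms that output an Ising model, as in the question of [DKY]. We make no claim about other representations, and we do not optimize $\varepsilon_0$.

### The main idea

A fitted model can agree with the truth on everything seen in the data and still put most of its mass on an unseen phase. Our estimator prevents this by making its energy error nearly unbiased at *every* configuration. Our lower bounds build an unseen phase that encodes a satisfying assignment. The true model suppresses this phase by couplings that the samples do not reveal. Any accurate output must suppress it too, and we decode the assignment from the way it does so.

We use interaction screening [VMLC], Le Cam's one-step correction, secret-shared circuits in the spirit of [ISW], Tseitin's parity constraints, circuit embeddings as in [BMV, RV], and phase gadgets in the spirit of [Sly].

Real numbers, convex minimizers and random draws are computed to polynomially many bits. The resulting errors are exponentially small, and we suppress them.

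## 2. Proof of Theorem 1

In this section, $A\lesssim B$ means $A\le e^{C'(1+\lambda)}B$ for an absolute constant $C'$ that does not depend on $C$. We choose $C$ last.

Split the data into three batches, and let $N$ now denote the batch size. Put $\eta=\sqrt{d\log n/N}$. Then $d\eta^2\le n\eta^2=O(1/K)$.

### 2.1 The estimator

Let $Z_i(x)=(1,(x_j)_{j\sim i})$ and $\theta_i=(h_i,(J_{ij})_{j\sim i})$, with neighbours taken in $G$. Write $\mathbb E_b$ for the average over batch $b$. The interaction screening loss is
$$L_{i,b}(t)=\mathbb E_b\,e^{-X_i\,t\cdot Z_i(X)}.$$
For $b=1,2$, let $\theta_i^{(b)}$ minimize this convex function over $\|t\|_1\le\lambda+1$. Set
$$\tilde\theta_i=\theta_i^{(2)}-\big[\nabla^2L_{i,1}(\theta_i^{(1)})\big]^{-1}\nabla L_{i,3}(\theta_i^{(2)}).$$
Output $\hat h_i=\tilde\theta_{i0}$ and $\hat J_{ij}=(\tilde\theta_{ij}+\tilde\theta_{ji})/2$.

Define $\zeta_i(x)=x_ie^{-x_i\theta_i\cdot Z_i}$. Summing over the two values of $x_i$ gives, for any $s$ not depending on $x_i$,
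$$\mathbb E[x_i\zeta_i\mid x_{-i}]=\operatorname{sech}(\theta_i\cdot Z_i),\qquad \mathbb E[\zeta_ie^{-x_is}\mid x_{-i}]=-\operatorname{sech}(\theta_i\cdot Z_i)\sinh s. \tag{1}$$
In particular, $\mathbb E[\zeta_i\mid x_{-i}]=0$. Since $\sinh$ is odd, the expected score has no quadratic term. This is the reason for using this loss.

### 2.2 Two lemmas

Inequalities related to the first lemma appear in [Ch, DDDK].

**Lemma 5.** (a) For all $a\in\mathbb R^n$, we have $|a|^2\lesssim\operatorname{Var}(a\cdot X)$.

(b) If each $f_i$ is affine and does not depend on $x_i$, then $\mathbb E(\sum_i\zeta_if_i)^2\lesssim\sum_i\mathbb Ef_i^2$.

*Proof.* Let $a_{ij}$ be the coefficient of $x_j$ in $f_i$. Fix $i\ne j$ and condition on all other spins. Then $f_i=b+a_{ij}x_j$ and $f_j=b'+a_{ji}x_i$.

Consider the conditional expectations of $\zeta_i\zeta_jm$, for $m\in\{1,x_i,x_j,x_ix_j\}$, as functions of $J_{ij}$. This parameter enters both the law and the $\zeta$'s. Between $0$ and its true value, the four derivatives are $\lesssim1$ in absolute value. At $J_{ij}=0$ the two spins are independent, so by (1) the first three expectations vanish and the last lies in $[0,1]$. Hence
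$$|\mathbb E[\zeta_if_i\zeta_jf_j\mid\text{rest}]|\lesssim|a_{ij}a_{ji}|+|J_{ij}|(|b|+|a_{ij}|)(|b'|+|a_{ji}|).$$
Use $|b|\le|f_i|+|a_{ij}|$, the analogous bound for $b'$, and $\sum_j|J_{ij}|\le\lambda$. Summing, and adding the diagonal terms, gives
$$\mathbb E\Big(\sum_i\zeta_if_i\Big)^2\lesssim\sum_i\mathbb Ef_i^2+\sum_{i\ne j}a_{ij}^2. \tag{2}$$

The centred variable $S=\sum_ia_i\zeta_i$ therefore has $\mathbb ES^2\lesssim|a|^2$. By (1), $\operatorname{Cov}(a\cdot X,S)\ge e^{-\lambda}|a|^2$. Cauchy–Schwarz proves (a). By (a), $\sum_ja_{ij}^2\lesssim\mathbb Ef_i^2$, so (2) proves (b). ∎

Let $M_i=\mathbb E[\operatorname{sech}(\theta_i\cdot Z_i)Z_iZ_i^\top]$, which is invertible by (a). Put $V_i=M_i^{-1/2}Z_i$. Then $I\preceq\mathbb EV_iV_i^\top\preceq e^\lambda I$.

If $f$ is affine in at most $d$ coordinates and has gradient $a$, then for $y\in[-1,1]^n$,
$$|f(y)|\le|\mathbb Ef|+2\sqrt d\,|a|\lesssim\sqrt d\,(\mathbb Ef^2)^{1/2}.$$
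Taking $f=w\cdot V_i$ for unit vectors $w$ gives
$$|V_i(y)|\lesssim\sqrt d\qquad\text{for all }y\in[-1,1]^n. \tag{3}$$

**Lemma 6.** Fix $i$ and $b\in\{1,2\}$, and drop the index $i$. Put $u=M^{1/2}(\theta^{(b)}-\theta)$ and $g=\mathbb E_b[\zeta V]$. With probability at least $1-n^{-10}$:

1. $|u-g|\lesssim\eta^2$ and $\sup_x|u\cdot V(x)|\le1/10$.
2. Under both $\mu$ and the empirical measure of the batch, for all $w$,
$$\mathbb E(u\cdot V)^6\lesssim\eta^6,\qquad \mathbb E(u\cdot V)^2(w\cdot V)^2\lesssim\eta^2|w|^2. \tag{4}$$
3. $\|M^{-1/2}\nabla^2L_b(\theta^{(b)})M^{-1/2}-I\|\lesssim\eta$.

*Proof.* The matrix $\hat H=\mathbb E_b[e^{-X_i\theta\cdot Z}VV^\top]$ has mean $I$. By (3) and the matrix Bernstein inequality, $\|\hat H-I\|\lesssim\eta$ except with probability $n^{-20}$. In particular $\|\mathbb E_bVV^\top\|\lesssim1$.

For fixed $w$, the scalar Bernstein inequality gives $|w\cdot g|\lesssim|w|\sqrt{\log n/N}$ except with probability $n^{-20}$. Applied to the coordinate vectors, it gives $|g|\lesssim\eta$. Applied to $w=V(x)$, it gives $|g\cdot V(x)|\lesssim\eta$ for each fixed $x$. The same holds at each sample point, because that point's own summand contributes $\lesssim d/N$ and the other summands are independent of it.

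By Markov's inequality, except with probability $2n^{-17}$, the bound $|g\cdot V|\lesssim\eta$ fails on a set of mass at most $n^{-3}$ under each of the two measures. On that set, $|g\cdot V|\lesssim\sqrt d\,\eta$. Thus (4) holds with $g$ in place of $u$.

In the coordinates $u$, the loss has gradient $-g$ and Hessian $\hat H$ at zero. On the ball of radius $5|g|$ we have $\sup_x|u\cdot V|\le1/10$, by (3) and the choice of $K$. This supremum equals $\|M^{-1/2}u\|_1$, so the ball is interior to the feasible set. The Hessian on the ball is at least $I/2$. By convexity, the minimizer is unique, is a stationary point, and satisfies $|u|\le4|g|$.

Put $r=u-g$. Expanding the stationarity equation $\mathbb E_b[\zeta e^{-X_iu\cdot V}V]=0$ gives
$$r=(I-\hat H)u+\mathbb E_b[RV],\qquad|R|\lesssim(u\cdot V)^2.$$
By Cauchy–Schwarz, $|\mathbb E_b[RV]|\lesssim(\mathbb E_bR^2)^{1/2}$. Therefore
$$|r|\lesssim\eta^2+(\mathbb E_b(g\cdot V)^4)^{1/2}+(\mathbb E_b(r\cdot V)^4)^{1/2}\lesssim\eta^2+\sqrt d\,|r|^2.$$
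Since $\sqrt d\,|r|\lesssim\sqrt d\,\eta$ is small, the last term can be absorbed. This proves item 1.

It follows that $\sup_x|r\cdot V|\lesssim\sqrt d\,\eta^2\le\eta$, so (4) passes from $g$ to $u$. Finally, the Hessians at $u$ and at $0$ differ in a unit direction $w$ by $\lesssim\mathbb E_b|u\cdot V|(w\cdot V)^2$. This is $\lesssim\eta$ by (4) and Cauchy–Schwarz, which proves item 3. ∎

### 2.3 The energy error

Let $\mathcal G$ be the event that Lemma 6 holds for all $i$ and both batches. Its probability is at least $0.99$. Let $u_i,g_i$ refer to batch 2. Let $P_i$ be the inverse of the normalized Hessian in item 3 for batch 1, so that $\|P_i-I\|\lesssim\eta$.

Put $\psi_i=\zeta_ie^{-x_iu_i\cdot V_i}V_i$. By (1) and (4), $\mathbb E\psi_i=-u_i+c_i$ with $|c_i|\lesssim\eta^3$. Hence
$$M_i^{1/2}(\tilde\theta_i-\theta_i)=u_i+P_i\mathbb E_3\psi_i=P_i(\mathbb E_3-\mathbb E)\psi_i+(I-P_i)g_i+e_i, \tag{5}$$
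where $e_i=(I-P_i)(u_i-g_i)+P_ic_i$ has norm $\lesssim\eta^3$.

Fix any $y\in\{\pm1\}^n$. The fitted exponent minus the true exponent at $y$ is
$$D(y)=\sum_iw_i\cdot M_i^{1/2}(\tilde\theta_i-\theta_i),\qquad w_i=y_iV_i(y/2).$$
By (3), $|w_i|\lesssim\sqrt d$. Write $D=D_3+D_2+D_0$ according to the three terms of (5), in order.

* On $\mathcal G$, we have $D_0^2\lesssim n^2d\eta^6\lesssim nd/N$.
* Given a good first batch, $D_2$ is the average over batch 2 of the centred variable $\sum_i\zeta_i\,w_i^\top(I-P_i)V_i$. Its absolute value is $\lesssim nd$ by (3). Its variance is $\lesssim nd$ by Lemma 5(b).
* Given good first and second batches, $D_3=(\mathbb E_3-\mathbb E)S$, where $S=\sum_i\zeta_ie^{-x_iu_i\cdot V_i}(P_iw_i)\cdot V_i$. Again $|S|\lesssim nd$. Write each exponential as $1+O(|u_i\cdot V_i|)$. Lemma 5(b) and (4) give $(\mathbb ES^2)^{1/2}\lesssim\sqrt{nd}+n\eta\sqrt d\lesssim\sqrt{nd}$.

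If $\bar Y$ is the average of $N$ independent centred variables with $|Y|\le B$ and $\mathbb EY^2\le B$, where $B\le N/3$, then $\mathbb Ee^{\pm3\bar Y}\le e^{9B/N}$. Apply this to $D_2$ and $D_3$. Convexity of $\cosh$ gives
$$\mathbb E_{\rm data}[1_{\mathcal G}(\cosh D(y)-1)]\lesssim nd/N\qquad\text{for every }y.$$
Finally,
$$\mathrm{KL}(\mu\|\hat\mu)=\log\mathbb E_\mu e^D-\mathbb E_\mu D\le\mathbb E_\mu(e^D-1-D)\le2\,\mathbb E_\mu(\cosh D-1).$$
Fubini's theorem and Markov's inequality prove Theorem 1. ∎

## 3. Hiding a phase from quadratic functions

By Valiant and Vazirani [VV], NP = RP if a randomized polynomial-time algorithm finds the satisfying assignment of every uniquely satisfiable formula with probability at least $1/2$. Fix such a formula $\varphi$, with solution $z^*\in\{0,1\}^k$. By adding variables forced to zero, assume that $\varphi$ has size $O(k)$ and that $k$ is large. All constructions below have size $\mathrm{poly}(k)$.

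We use circuits of AND, XOR and NOT gates, in which no gate uses the same wire twice. The inputs are $v=(f,z,z')\in\{0,1\}\times\{0,1\}^k\times\{0,1\}^k$ and a string $r$. The circuit computes an accept bit and outputs $y_1,\dots,y_m$. It accepts in exactly two cases:

* *visible runs*, where $v=0$;
* *hidden runs*, where $f=1$ and $\varphi(z)=1$.

There are $2^k$ times as many hidden runs as visible runs. We require that, when $v=0$, each wire depends on at most three bits of $r$. The outputs will be specified in Sections 4 and 6.

### 3.1 Secret sharing

Represent each wire as a sum $w=w_1+w_2+w_3$ of three *shares* over $\mathbb F_2$. Keep each $y_i$ as an additional unshared variable. Each gate, each output, and the acceptance condition becomes an equation
$$t_1+\dots+t_L=0,\qquad4\le L\le12.$$
Each term is the constant 1, an output bit, a share, or a product of shares of two different wires. For a gate with result $w$, let $t_L=w_3$. For an output, let $t_L=y_i$.

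For each equation, introduce new *masks* $e_{uu'}=e_{u'u}$ on the edges of the complete graph on $\{1,\dots,L\}$. Replace the equation by $L$ *checks*:
$$t_u+\sum_{u'\ne u}e_{uu'}=0\qquad(u=1,\dots,L).$$
Add one unconstrained reference bit $g$, regarded as a variable of every check. The *view* of a check is the list of values of its variables.

The checks of an equation sum to that equation. So every solution of the checks encodes an accepted run.

Call the following variables *free*: $g$, all shares of input wires, the first two shares of every other wire, and the masks with $u,u'<L$. Let $F$ be their number. Taking the equations in circuit order, check $u<L$ determines $e_{uL}$, and check $L$ then determines $t_L$. The exception is the last check of the acceptance equation, which is a pure test. Thus the sets $\mathcal V$ and $\mathcal H$ of visible and hidden solutions satisfy
$$|\mathcal V|=2^{F-2k-1},\qquad|\mathcal H|=2^k|\mathcal V|.$$

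A uniform element of $\mathcal V$ is generated by independent fair bits: $r$, $g$, two shares of each wire, and the free masks. Each view depends on $O(1)$ of these bits. Sampling from $\mathcal V$ does not require $z^*$.

**Lemma 7.** Choose a uniform solution encoding a given accepted run. The joint law of the views of any two checks depends on the run only through the output bits occurring in those checks.

*Proof.* The two checks involve at most two shares of each wire. Those shares and $g$ are therefore independent fair bits, whatever the run.

Given all shares and outputs, the masks of different equations are independent. Within an equation, relabel so that neither check has index $L$. The masks not incident to $L$ are then independent fair bits. For each of the two checks, its remaining mask is determined by these bits and its own term. ∎

Call a function on solutions *pairwise* if it is a sum of functions of two views each. By Lemma 7, if $\Phi$ is pairwise, then
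$$\mathbb E[\Phi\mid\text{run}]=Q(y) \tag{6}$$
for a polynomial $Q$ of degree at most 2 in the signs $(-1)^{y_i}$. The same $Q$ serves for visible and hidden runs.

In our circuits, any two outputs take all four values on visible runs. So $Q$ can be computed term by term from visible runs, by averaging over $O(1)$ bits for each term.

**Lemma 8.** There is an absolute constant $\delta_0>0$ such that every pairwise $\Phi$ with $\Pr_{\mathcal V}(|\Phi|>2)\le\delta_0$ satisfies $\mathbb E_{\mathcal V}\Phi^2\le16$.

*Proof.* On $\mathcal V$, the function $\Phi$ is a polynomial in independent fair bits, of degree at most an absolute constant $C_0$. Bonami's inequality [OD, Ch. 9] gives $\mathbb E\Phi^4\le9^{C_0}(\mathbb E\Phi^2)^2$. If $\mathbb E\Phi^2>16$, the Paley–Zygmund inequality gives $\Pr(|\Phi|>2)\ge\frac9{16}9^{-C_0}$. Take $\delta_0=9^{-C_0}/2$. ∎

From now on, $\varepsilon_0\le\delta_0/1000$.

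### 3.2 The logical Ising model

Give each check its own spin for each of its variables, and spins for four auxiliary bits $c_0,\dots,c_3$. Within a check, a bit $b$ is stored as the spin $\sigma_g(-1)^b$, where $\sigma_g$ is that check's copy of $(-1)^g$. Quadratic polynomials in these bits are then zero-field quadratic polynomials in the spins.

Write $t_u=bb'$, allowing factors equal to 1. Give the check the following penalty, computed over the integers:
$$(bb'-2bc_0-2b'c_0+3c_0)+\Big(c_0+\sum_{u'\ne u}e_{uu'}-2c_1-4c_2-8c_3\Big)^2.$$
The first bracket is Rosenberg's penalty: it is nonnegative, and is zero exactly when $c_0=bb'$. So the whole penalty vanishes exactly when the check holds and the auxiliary bits take their unique correct values.

Arrange the copies of each variable, including $g$, in a path. Add a *link* penalty $(1-\sigma_a\sigma_b)/2$ for consecutive copies. Let $\mathrm{Pen}$ be the total penalty, and let $n_0$ be the number of these *logical spins*. It is linear in the circuit size. We identify the zeros of Pen with $\mathcal V\cup\mathcal H$. We have
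$$-12k\,\mathrm{Pen}(\sigma)=\text{const}+\sum_{a<b}K_{ab}\sigma_a\sigma_b,\qquad K_{ab}\in\mathbb Z,\quad\sum_b|K_{ab}|=O(k).$$

A configuration is determined by three pieces of data: one copy of each free variable, the set of violated links, and the identities and spins of the checks with nonzero penalty. Indeed, the violated links let us recover all copies of a variable from any one copy, and we can then proceed through the checks in order. Hence at most $2^F(C_1n_0)^j$ configurations have penalty $j\ge1$, for an absolute constant $C_1$. It follows that
$$\sum_{\sigma:\,\mathrm{Pen}(\sigma)\ge1}e^{-12k\,\mathrm{Pen}(\sigma)}\le e^{-10k}|\mathcal V|. \tag{7}$$

### 3.3 Blocks

To obtain degree 4, replace each logical spin by a *block*. This is a ferromagnet on the grid
$$\{0,\dots,5\ell(R+1)\}\times\{0,\dots,\ell\},$$
with *ports* at $(5\ell i,0)$ for $1\le i\le R$. We take $R=C_2k$ and $\ell=C_3R$, for large integer constants $C_2,C_3$. A block has $O(k^3)$ vertices. Different blocks are joined only at ports, with at most one connecting edge per port.

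## 4. Proof of Theorem 3

We recover an arbitrary bit $z_j^*$. Let $r\in\{0,1\}^3$, and let the circuit output
$$y=\begin{cases}(r_1,\ r_2,\ r_3,\ r_1+r_2+r_3)&\text{if }f=0,\\(r_1,\ r_1+z_j,\ r_3,\ r_3+z_j+1)&\text{if }f=1.\end{cases}$$
Let $s_i$ be the logical spin storing $y_i$. Put $\chi=(-1)^{z_j^*}$ and $T=s_1s_2-s_3s_4$. Then $T=0$ on $\mathcal V$, and $T=2\chi$ on $\mathcal H$.

Consider the logical model with exponent $-12k\,\mathrm{Pen}-k\chi T$. Relative to $\mathcal V$, the set $\mathcal H$ has weight $2^ke^{-2k}$. By (7), the other configurations have relative weight at most $e^{-8k}$. So this model is within $O(e^{-k})$ of uniform on $\mathcal V$.

Replace the logical spins by blocks with internal coupling $\beta$. Implement each integer coupling by the corresponding number of connecting edges of weight $\pm1$. The resulting model $\mu$ lies in $\mathcal S(1,\beta)$ and has $n=\mathrm{poly}(k)$ spins. Its graph does not depend on $\chi$. Conditional on all blocks being constant, it is the logical model.

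**The blocks are almost always constant.** Suppose a block has at least $t$ ports of each sign. Then it has at least $t$ disagreeing edges. This is clear if all columns above its plus ports, or all columns above its minus ports, are nonconstant. Otherwise there is an all-plus column and an all-minus column, so all $\ell+1\ge t$ rows are nonconstant.

Given $x$, obtain $\bar x$ by setting each block to the majority of its ports, with ties decided by the first port. Let $\Gamma$ be the set of disagreeing edges inside blocks. At most $|\Gamma|$ ports change, so $\mu(x)\le\mu(\bar x)e^{(2-2\beta)|\Gamma|}$. The pair $(\bar x,\Gamma)$ determines $x$. Hence some block is nonconstant with probability at most $(1+e^{2-2\beta})^{2n}-1=O(ne^{-2\beta})$.

Let $\nu$ be uniform on the block-constant configurations representing $\mathcal V$. Since $N\le\mathrm{poly}(k)$ and $Nne^{-2\beta}\to0$, we have $\mathrm{TV}(\mu^{\otimes N},\nu^{\otimes N})=o(1)$. Run the learner on samples from $\nu$. With probability at least $2/3-o(1)$, its output satisfies $\mathrm{TV}(\hat\mu,\nu)\le2\varepsilon_0$. Assume this event.

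**Decoding.** On block-constant configurations, put $D(\sigma)=\log(|\mathcal V|\hat\mu(\sigma))$. This is quadratic in the logical spins, hence pairwise. We know it up to an additive constant.

The total variation bound gives $\Pr_{\mathcal V}(|D|>2)\le6\varepsilon_0$. So $|\mathbb E_{\mathcal V}D|\le4$ by Lemma 8. On the other hand, $2^k\mathbb E_{\mathcal H}e^D=\hat\mu(\mathcal H)\le1$. Jensen's inequality gives $\mathbb E_{\mathcal H}D\le-k\log2$.

Compute the nonconstant coefficients of the polynomial $Q$ in (6) for $\Phi=D$. Over visible runs, every nonconstant monomial of degree at most 2 has mean zero. Over hidden runs the same is true, except that $(-1)^{y_1+y_2}=\chi$ and $(-1)^{y_3+y_4}=-\chi$. Writing $Q_{12},Q_{34}$ for these two coefficients,
$$\chi\,(Q_{12}-Q_{34})=\mathbb E_{\mathcal H}D-\mathbb E_{\mathcal V}D\le4-k\log2<0.$$
This reveals $\chi$. Repetition and majority vote recover every bit of $z^*$, so NP = RP. ∎

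## 5. Blocks at a fixed temperature

For Theorem 2 the couplings are bounded, so the blocks fluctuate. Let $\mathbb P_B$ be the law of a single block with coupling $\frac12\log200<3$.

**Lemma 9.** One can compute in polynomial time numbers $\rho_p\in[1/2,1]$ such that, for every assignment $(x_p)$ to the ports,
$$\mathbb P_B\big((x_p)_p\big)=(1\pm e^{-k})\,\frac12\sum_{s=\pm1}\prod_p\frac{1+s\rho_px_p}2. \tag{8}$$
One can also sample from $\mathbb P_B$, conditional on any port assignment, in polynomial time.

*Proof.* The set $\Gamma$ of disagreeing edges is a cut, with probability proportional to $200^{-|\Gamma|}$. An edge set is a cut exactly when it meets each unit square in an even number of edges. Call two edges adjacent if they lie on a common square. Components will refer to this adjacency.

Let $\Gamma'$ be an independent copy of $\Gamma$. If $S$ is a union of components of $\Gamma\cup\Gamma'$, then $\Gamma\cap S$ and $\Gamma'\cap S$ are cuts. For a fixed cut $c$, the injection $\Gamma\mapsto\Gamma\setminus c$ gives $\Pr(\Gamma\supseteq c)\le200^{-|c|}$. So a given set of $j$ edges is a component of $\Gamma\cup\Gamma'$ with probability at most $(3/200)^j$.

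Each edge has at most six neighbours, so it belongs to at most $(6e)^j\le17^j$ connected sets of size $j$. Hence, except with probability $\delta=|E(B)|2^{-\ell}$, all components of $\Gamma\cup\Gamma'$ have fewer than $\ell$ edges. Call this the good event.

Say that a component is *near* a port $p$ if it contains a bottom-row edge whose midpoint is within distance $\ell$ of $p$. Define $\xi_p(\Gamma)=(-1)^{j_p}$, where $j_p$ counts the bottom-row edges to the left of $p$ in components of $\Gamma$ near $p$.

*The ports equal $\xi$ up to a global sign.* Work on the good event. A component that is near a port, or meets the bottom row between two ports, cannot reach the other three sides of the grid. Being a cut, it has an even number of bottom-row edges. Counting disagreements along the bottom row between ports $p$ and $p'$ therefore gives $x_px_{p'}=\xi_p\xi_{p'}$. Given $\Gamma$, the configurations $x$ and $-x$ are equally likely. So the law of the ports is within $\delta$ of the law of $s\xi$, where $s$ is an independent fair sign.

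*The $\xi_p$ are almost independent.* Swap $\Gamma$ and $\Gamma'$ on the components of their union that are near $p$. This is a measure-preserving involution. On the good event it replaces $\xi_p(\Gamma)$ by $\xi_p(\Gamma')$ and leaves the other $\xi_{p'}(\Gamma)$ unchanged. So making $\xi_p$ independent of the rest changes the law by at most $\delta$. By induction, the law of $\xi$ is within $R\delta$ of the product of its marginals.

*They are biased.* On the good event, $\xi_p=-1$ requires a component of $\Gamma$ with bottom-row edges on both sides of $p$. If it has $j$ edges, it contains one of the $j$ bottom-row edges immediately to the left of $p$. Thus
$$\Pr(\xi_p=-1)\le\delta+\sum_{j\ge1}j(17/200)^j<1/8.$$

With $\rho_p=\mathbb E\xi_p\ge3/4$, we obtain (8) with additive error $O(R\delta)$. For distinct ports,
$$\rho_p^2=\frac{\mathbb E[x_px_{p'}]\,\mathbb E[x_px_{p''}]}{\mathbb E[x_{p'}x_{p''}]}+O(R\delta).$$
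Replace $\rho_p$ by the value this formula gives, capped at 1. The additive error becomes $O(R^2\delta)$. Every port assignment has probability at least $(200^{-3}/2)^R$, because ports have three neighbours in the block. Taking $C_3$ large gives the multiplicative bound (8).

*Computation.* The partition function of a zero-field planar Ising model, with couplings of either sign and rational $e^{2J}$, is computable in polynomial time [Ka, Fi]. Prescribing the spins of some ports amounts, up to a factor 2, to merging them into one vertex and changing some signs. The graph stays planar because the ports lie on the outer face. It also stays planar as we prescribe further vertices adjacent to the prescribed set, since this contracts edges. We can therefore compute the correlations above, and sample the conditional law one vertex at a time. ∎

## 6. Proof of Theorem 2

Choose an integer $c$ with $c\gamma>1$ and $c(1-\gamma)>5$. Set
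$$n=k^c,\qquad m=2\lfloor8kn^\gamma\rfloor,\qquad\tau=16k/m\in[n^{-\gamma},2n^{-\gamma}].$$
Then $m\tau^2\to0$. A learner using $N=o(n^{2\gamma})$ samples has $N\tau^2\to0$.

Fix a matrix $A\in\mathbb F_2^{m\times k}$. Use the circuit with $r\in\{0,1\}^m$ and output
$$y=(1+f)\,r+f\,Az.$$
It has size $O(mk)$. Its output is uniform on visible runs and equals $y^*=Az^*$ on hidden runs. The blocks use $O(mk^4)\le n$ spins in total, and we pad with isolated spins.

### 6.1 The base model

Use the blocks of Lemma 9. Implement $K_{ab}$ by $10|K_{ab}|$ connecting edges. An edge between ports $p,p'$ has weight $w$ given by
$$\rho_p\rho_{p'}\tanh w=\operatorname{sign}(K_{ab})\tanh(1/10).$$
Thus $1/10\le|w|\le1/2$. Leave a spare port in every block. Let $H_0$ be the resulting exponent. It can be computed without $z^*$.

For a logical configuration $\sigma$, define a law $\kappa(\cdot\mid\sigma)$ on physical configurations by three steps.

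1. Independently for each connecting edge $pp'$ between blocks $a,b$, draw $(x_p,x_{p'})$ with weights $\frac14(1+\rho_p\sigma_ax_p)(1+\rho_{p'}\sigma_bx_{p'})e^{wx_px_{p'}}$.
2. Independently draw each unused port $p$ of block $a$ with mean $\rho_p\sigma_a$. Draw the isolated spins uniformly.
3. Fill in each block from $\mathbb P_B$, conditional on its ports.

The weights in step 1 sum to $\cosh w\,(1+\rho_p\rho_{p'}\sigma_a\sigma_b\tanh w)$. This is proportional to $\exp(\operatorname{sign}(K_{ab})\sigma_a\sigma_b/10)$. Applying (8) to each block therefore shows that $e^{H_0(x)}$ is proportional to
$$(1\pm e^{-k/2})\sum_\sigma e^{-12k\,\mathrm{Pen}(\sigma)}\kappa(x\mid\sigma).$$

Let $\nu_0$ and $\nu_1$ be the averages of $\kappa(\cdot\mid\sigma)$ over $\mathcal V$ and $\mathcal H$. By (7), a constant multiple $\tilde\nu$ of $e^{H_0}$ satisfies, pointwise,
$$\tilde\nu=(1\pm e^{-k/2})(\nu_0+2^k\nu_1+\nu_{\rm err}), \tag{9}$$
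where $\nu_{\rm err}$ is a nonnegative measure of mass at most $e^{-10k}$. We can sample $\nu_0$ in polynomial time.

Use a separate uniform seed for each draw in steps 1–3. Write the result as $x=X(\sigma,\omega)$, where the collection of seeds $\omega$ is independent of $\sigma$. For fixed $\omega$, block $a$ depends only on $\sigma_a$ and its logical neighbours. Each such neighbour is in the same check or is a linked copy of $\sigma_a$. On solutions, the block is therefore a function of one view. Consequently,
$$\text{if }D\text{ is quadratic, then }\sigma\mapsto D(X(\sigma,\omega))\text{ is pairwise for every }\omega. \tag{10}$$

### 6.2 Suppressing the hidden phase invisibly

Let $U_i$ be the spin at the spare port of the block storing $y_i$, and put $\chi_i=(-1)^{y_i^*}$. For a bijection $\pi$ from the first half of $\{1,\dots,m\}$ to the second half, define
$$L_\pi=\prod_{i\le m/2}\big(1-\tau\chi_i\chi_{\pi(i)}U_iU_{\pi(i)}\big),\qquad\mu_\pi\propto e^{H_0}L_\pi.$$
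This adds a matching with couplings $\pm\operatorname{artanh}\tau$. So $\mu_\pi\in\mathcal S(n^{-\gamma},3)$. These models appear only in the analysis, and the reduction never constructs them.

Under $\nu_0$ the $U_i$ are independent fair signs. Hence
$$\mathbb E_{\nu_0}L_\pi=1,\qquad\operatorname{Var}_{\nu_0}L_\pi=(1+\tau^2)^{m/2}-1=o(1). \tag{11}$$
Given a hidden solution, the $U_i$ are independent with means $\rho_i(-1)^g\chi_i$, where $\rho_i\ge1/2$. So $\mathbb E_{\nu_1}L_\pi\le(1-\tau/4)^{m/2}\le e^{-2k}$. Also $L_\pi\le e^{8k}$ everywhere. Therefore
$$\int L_\pi\,d(2^k\nu_1+\nu_{\rm err})\le e^{-k}. \tag{12}$$
By (9), $\mu_\pi$ is within $e^{-\Omega(k)}$ of $L_\pi\nu_0$. By (11), it is within $o(1)$ of $\nu_0$.

Now choose $\pi$ uniformly. Expanding the products gives
$$\mathbb E_{\nu_0}[L_\pi L_{\pi'}]=\prod_{\text{cycles }\mathcal C\text{ of }\pi^{-1}\pi'}(1+\tau^{2|\mathcal C|})\le\exp(\tau^2\,\mathrm{fix}+m\tau^4),$$
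where fix is the number of fixed points of $\pi^{-1}\pi'$. For a uniform permutation, the factorial moments of fix are at most 1. So $\mathbb E\,t^{\mathrm{fix}}\le e^{t-1}$ for $t\ge1$. The chi-square divergence of $\mathbb E_\pi(L_\pi\nu_0)^{\otimes N}$ from $\nu_0^{\otimes N}$ is thus at most
$$\exp\big(e^{N\tau^2}-1+Nm\tau^4\big)-1=o(1).$$

The learner succeeds on each $\mu_\pi$, and $N\le\mathrm{poly}(k)$. It follows that, when run on samples from $\nu_0$, with probability at least $2/3-o(1)$ it outputs an Ising model with
$$\mathrm{TV}(\hat\mu,\nu_0)\le2\varepsilon_0. \tag{13}$$

### 6.3 The output singles out $y^*$

Assume (13), and write $\hat\mu=e^D\tilde\nu$. The function $D$ is quadratic, and we know it up to an additive constant.

On $\{D>2\}$ we have $\hat\mu\ge2\nu_0$, so this set has $\nu_0$-mass at most $2\varepsilon_0$. For the other tail, fix any $\pi$ and let $B=\{D<-2,\ L_\pi\ge1/2\}$. By (9) and (12), $\hat\mu(B)\le\nu_0(B)/2+o(1)$. Thus $\nu_0(B)\le4\varepsilon_0+o(1)$. By (11), $\nu_0(L_\pi<1/2)=o(1)$. Altogether,
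$$\nu_0(|D|>2)\le8\varepsilon_0. \tag{14}$$
Since $\hat\mu$ has mass 1, (9) also gives
$$\mathbb E_{\nu_1}e^D\le2^{1-k}. \tag{15}$$

Draw fresh seeds $\omega$. Let $Q_\omega$ be the polynomial (6) for the pairwise function in (10). Norms and means of polynomials below refer to uniform $y$.

By (14) and Markov's inequality, the hypothesis of Lemma 8 holds with probability at least $0.99$ over $\omega$. In that case $\|Q_\omega\|_2\le4$, since $Q_\omega$ is a conditional expectation.

By (6), (15) and Jensen's inequality, $\mathbb E_\omega e^{Q_\omega(y^*)}\le2^{1-k}$. Hence $Q_\omega(y^*)\le-k/2$ with probability $1-o(1)$.

We can compute $q=Q_\omega-\mathbb EQ_\omega$, because the unknown constant cancels. Replace $q$ by zero if $\|q\|_2>4$. We have proved the following.

> For every $A$, a randomized polynomial-time procedure outputs a polynomial $q$ of degree at most 2 with $\|q\|_2\le4$. With probability at least $1/2$, it satisfies $|q(Az^*)|\ge k/3$.

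### 6.4 Decoding

Choose $A$ uniformly, with rows $A_1,\dots,A_m$. Expand
$$q(y)^2=\|q\|_2^2+\sum_{1\le|S|\le4}c_S(-1)^{\sum_{i\in S}y_i},\qquad|c_S|\le16.$$
Put $A_S=\sum_{i\in S}A_i$, which is uniform in $\mathbb F_2^k$ for each nonempty $S$. Since $q^2\ge0$ even when the procedure fails,
$$\mathbb E\sum_{1\le|S|\le4}c_S(-1)^{\langle A_S,z^*\rangle}\ge k^2/18-16\ge1. \tag{16}$$

Given a uniform vector $a\in\mathbb F_2^k$, predict $(-1)^{\langle a,z^*\rangle}$ as follows.

1. Choose $S$ uniformly among the at most $m^4$ sets in (16).
2. Choose $A$ uniformly subject to $A_S=a$.
3. Run the procedure, and output a random sign with mean $c_S/16$.

Here $A$ is uniform and independent of $S$. By (16), the prediction is correct with probability at least $\frac12+\frac1{32m^4}$.

The Goldreich–Levin theorem [GL] states that a randomized polynomial-time predictor of $\langle a,z^*\rangle$ with inverse-polynomial advantage yields, in polynomial time, a list containing $z^*$ with probability at least $1/2$. Testing the list against $\varphi$ finds $z^*$. Hence NP = RP. ∎
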